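\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Caffarelli-Kohn-Nirenberg inequality]{Uniqueness and stability for the Caffarelli-Kohn-Nirenberg inequality in the whole symmetry breaking region in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Caffarelli-Kohn-Nirenberg (CKN) inequality
\[
\bigg(\int_{\bbr^N}|x|^{-b(p+1)}|u|^{p+1}dx\bigg)^{\frac{2}{p+1}}\leq C_{a,b,N}\int_{\bbr^N}|x|^{-2a}|\nabla u|^2dx
\]
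for $a<0$ and $a<b<b_{FS}(a)$, where $b_{FS}$ is the Felli-Schneider curve. In this region the extremal functions are not radial and no formula for them is known. We prove that there is an absolute constant $N_0$ such that, for $N\ge N_0$ and \emph{every} $(a,b)$ in the region:
\begin{enumerate}
\item[$(1)$] the extremal function is nondegenerate, and unique up to scalar multiplications, dilations and rotations;
\item[$(2)$] the CKN deficit controls the squared distance to this single orbit, and the optimal local stability constant equals
\[
(1+o(1))\frac{2(1+a-b)}{N}\big(\sqrt{1+8\beta}-1\big)
\]
as $N\to\infty$, uniformly in $(a,b)$, with an explicit $\beta=\beta(a,b,N)\in(0,1)$.
\end{enumerate}

\vspace{3mm}\noindent{\bf Keywords:} Caffarelli-Kohn-Nirenberg inequality; Symmetry breaking; Uniqueness; Sharp stability.

\vspace{3mm}\noindent{\bf AMS} Subject Classification: 35A02; 35A23; 35B06; 35J20.
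\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Caffarelli-Kohn-Nirenberg (CKN) inequality \cite{CKN}
\begin{equation}\label{ckn}
\bigg(\int_{\bbr^N}|x|^{-b(p+1)}|u|^{p+1}dx\bigg)^{\frac{2}{p+1}}\leq C_{a,b,N}\int_{\bbr^N}|x|^{-2a}|\nabla u|^2dx,
\end{equation}
where
\[
N\ge3,\quad a<a_c:=\frac{N-2}{2},\quad a\le b<a+1,\quad p=\frac{N+2(1+a-b)}{N-2(1+a-b)}.
\]
Here $C_{a,b,N}$ is the best constant, and $u$ belongs to the completion $D^{1,2}_a$ of $C_0^\infty(\bbr^N\setminus\{0\})$ for the norm $\|u\|^2=\int|x|^{-2a}|\nabla u|^2$. The Euler-Lagrange equation is
\begin{equation}\label{el}
-\operatorname{div}(|x|^{-2a}\nabla u)=|x|^{-b(p+1)}|u|^{p-1}u.
\end{equation}

Extremal functions exist unless $a=b<0$ (cf. \cite{CW}). Their shape is decided by the curve
\[
b_{FS}(a)=\frac{N(a_c-a)}{2\sqrt{(a_c-a)^2+N-1}}+a-a_c.
\]
For $a\ge0$, and for $a<0$ with $b\ge b_{FS}(a)$, they are generated by one explicit radial function \cite{CC,DEL}. In the \emph{symmetry breaking region}
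\begin{equation}\label{region}
a<0,\qquad a<b<b_{FS}(a),
\end{equation}
they are not radial \cite{FS}, although they are axially symmetric \cite{LW,SW}.

\medskip
Let $\cZ$ be the set of all extremal functions together with $0$, and let
\[
e(u)=\|u\|^2-C_{a,b,N}^{-1}\bigg(\int_{\bbr^N}|x|^{-b(p+1)}|u|^{p+1}dx\bigg)^{\frac2{p+1}}.
\]
Bianchi and Egnell \cite{BE} proved that $\dist^2(u,\cZ)\lesssim e(u)$ for $a=b=0$. Wei and Wu \cite{WW} extended this to the symmetric region, and also obtained the sharp stability of profile decompositions of \eqref{el} there. The first arXiv version of \cite{WW} includes the curve $b=b_{FS}(a)$, but the radial extremal is degenerate on it, and Frank and Peteranderl \cite{FP} showed that the correct power is then four. Critical points on the curve are treated in \cite{WW2,ZZ}. For the dependence of the constants on $N$, see \cite{DEFFL} for the Sobolev inequality and Li and Wei \cite{LiW} for the symmetric region.

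All these works start from the explicit extremal function. In the region \eqref{region} even uniqueness is recorded as unknown in \cite{WW}. Dolbeault and Esteban \cite{DE1,DE2} computed a non-radial branch numerically and conjectured that it carries the extremal functions. Our first result settles the uniqueness question in all high dimensions, without any further condition on $a$ and $b$.

\begin{theorem}\label{thm1}
There is an absolute constant $N_0$ such that the following holds whenever $N\ge N_0$ and \eqref{region} is satisfied.
\begin{enumerate}
\item[$(1)$] There is a positive solution $W_*$ of \eqref{el} such that
\[
\cZ=\{c\,\tau^{a_c-a}W_*(\tau Ox)\mid c\in\bbr,\ \tau>0,\ O\in O(N)\}.
\]
\item[$(2)$] The kernel in $D^{1,2}_a$ of the linearization of \eqref{el} at $W_*$ is spanned by $x\cdot\nabla W_*+(a_c-a)W_*$ and the functions $x_i\partial_jW_*-x_j\partial_iW_*$.
\end{enumerate}
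\end{theorem}

Although $W_*$ is not explicit, its local stability constant can be computed to leading order. Put
\begin{equation}\label{beta}
\Lambda=(a_c-a)^2,\quad \Lambda_{FS}=\frac{4(N-1)}{(p+1)^2-4},\quad \Xi=\frac{\Lambda-\Lambda_{FS}}{\Lambda-a_c^2},\quad \beta=(b-a)\,\Xi.
\end{equation}
In the region \eqref{region}, both $\Xi$ and $\beta$ lie in $(0,1)$. Let $\cZ_0\subset\cZ$ be the set of positive extremal functions that solve \eqref{el}, and let $\mathcal R(u)$ be the $(D^{1,2}_a)'$-norm of the difference of the two sides of \eqref{el}.

\begin{theorem}\label{thm2}
Let $N\ge N_0$ and assume \eqref{region}. Then
\begin{equation}\label{stab}
\dist^2(u,\cZ)\le C(a,b,N)\,e(u)\qquad\text{for all }u\in D^{1,2}_a.
\end{equation}
Moreover, the optimal local constants
\[
c_{loc}=\liminf_{\dist(u,\cZ)/\|u\|\to0}\frac{e(u)}{\dist^2(u,\cZ)},\qquad
c_{crit}=\liminf_{\dist(u,\cZ_0)\to0}\frac{\mathcal R(u)}{\dist(u,\cZ_0)}
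\]
are both of the form
\begin{equation}\label{const}
(1+o(1))\,\frac{2(1+a-b)}{N}\big(\sqrt{1+8\beta}-1\big),
\end{equation}
where $o(1)\to0$ as $N\to\infty$, uniformly for $(a,b)$ in the region \eqref{region}.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[$(1)$] Together with \cite{BE,FP,WW}, this gives the optimal stability exponent for $N\ge N_0$ wherever \eqref{ckn} has an extremal function. It is $4$ on the Felli-Schneider curve and $2$ everywhere else.
\item[$(2)$] The error in \eqref{const} is relative. The formula therefore gives the rate at which stability is lost at the curve ($\Xi\to0$), at the critical line ($b-a\to0$), and at the corner where they meet.
\item[$(3)$] We do not compute $N_0$, and our proof says nothing about $3\le N<N_0$. For the best constant in the global inequality $e(u)\ge c\dist^2(u,\cZ)$ we obtain only $0<c\le c_{loc}$.
\end{enumerate}
\end{remark}

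Let us describe the proof. As $N\to\infty$, an extremal function concentrates near one latitude of the cylinder and becomes a two-dimensional Gaussian after rescaling. If $\beta$ stays away from $0$, the limit is nondegenerate. If $\beta\to0$, it has an extra zero mode. We rule this mode out at finite $N$ by an exact conformal identity which contains $b-a$ as a factor, and this is what makes the argument uniform up to the critical line. Very close to the Felli-Schneider curve the identity has to be expanded to third order.

The pressure $P$ and the effective dimension $n$ used below come from \cite{DEL}. The conformal identity is of Kazdan-Warner type \cite{KW}. The test function leading to \eqref{cabre} is in the spirit of Cabr\'e and Capella \cite{CaCa}, and the moment estimates adapt classical concentration arguments, such as Herbst's (cf. \cite{BGL}). The Gaussian logarithmic Sobolev inequality as a large dimension limit is central in \cite{DEFFL}, and it is used for a uniqueness problem on Heisenberg groups in \cite{Heis}.

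\medskip
\noindent{\bf Notations.} In Sections 2--4 we work along an arbitrary sequence of parameters satisfying \eqref{region} with $N\to\infty$. We omit the index and pass to subsequences freely. Constants in $\lesssim$ are independent of the index, and statements are meant for large index. Given a sequence of probability measures, we write $F=O(\epsilon)$ or $F=o(\epsilon)$ for a \emph{function} $F$ if its $L^r$ norm $\|F\|_r$ is $O(\epsilon)$ or $o(\epsilon)$ for every fixed $r<\infty$. These relations can be multiplied, by H\"older's inequality. A function which is $O(1)$ and tends to $0$ in measure is $o(1)$.

\section{Preliminaries}
Set
\[
k=N-2,\qquad n=\frac{N}{1+a-b},\qquad \alpha=\frac{2\sqrt\Lambda}{n-2},\qquad \lambda=\Lambda-a_c^2.
\]
Then $p=\frac{n+2}{n-2}$, $b-a=1-\frac Nn$ and $\Lambda_{FS}=\frac{(n-2)^2(N-1)}{4(n-1)}$. Condition \eqref{region} says that $n>N$ and $\Lambda>\Lambda_{FS}$, that is, $(n-1)\alpha^2>N-1$. Note that
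\begin{equation}\label{lfs}
4(\Lambda_{FS}-a_c^2)=(n-N)\Big(N-1-\frac1{n-1}\Big)>0.
\end{equation}
The substitution $u(x)=|x|^{a-a_c}v(t,\omega)$, with $t=-\ln|x|$ and $\omega=x/|x|$, identifies $D^{1,2}_a$ with $H^1(\mathcal C)$, where $\mathcal C=\bbr\times\mathbb S^{N-1}$ and $\|v\|^2=\int_{\mathcal C}|\nabla v|^2+\Lambda v^2$. Equation \eqref{el} for positive functions becomes
\begin{equation}\label{cyl}
-\Delta v+\Lambda v=v^p\quad\text{in }\mathcal C.
\end{equation}
Let $\theta=\arccos\omega_N$. We call a function \emph{symmetric} if it depends only on $(t,\theta)$ and is even in $t$. We use the following known facts.
\begin{enumerate}
\item[(F1)] Normalized minimizing sequences for \eqref{ckn} are relatively compact in $H^1(\mathcal C)$ up to translations in $t$ (\cite{CW}, \cite[Proposition 3.1]{WW}).
\item[(F2)] After a scalar multiplication, a translation and a rotation, every extremal function is a positive symmetric solution of \eqref{cyl} with $\partial_\theta v\le0$ and $\partial_\theta v\not\equiv0$ (\cite{CW,FS,LW,SW}). We call such a $v$ a \emph{normalized extremal}.
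\item[(F3)] The radial solution $v_0$, given by $v_0^{p-1}=\frac{n(n-2)}4\alpha^2\cosh^{-2}(\alpha t)$, is extremal when $\Lambda=\Lambda_{FS}$ (\cite{DEL}).
\end{enumerate}
For fixed parameters, comparison and interior estimates show that a positive solution $v\in H^1(\mathcal C)$ is comparable to $e^{-\sqrt\Lambda|t|}$, and that its derivatives are bounded by multiples of $v$. Since $\sqrt\Lambda>a_c\to\infty$ and the axis $\{\sin\theta=0\}$ has codimension $N-1$, all integrations by parts below are justified for large $N$.

\medskip
To a positive solution $v$ we attach $P$, $w$, $Z$ and $\mu$ by
\[
v^{p-1}=\frac{n(n-2)}{4P^2},\qquad w=\log P,\qquad Z=\int_{\mathcal C}v^{p+1},\qquad d\mu=Z^{-1}v^{p+1}\,dt\,d\omega.
\]
Thus $\mu$ is a probability measure with density proportional to $P^{-n}$. We write $\av{F}=\int F\,d\mu$ and
\[
\Gamma H=\frac1nP^2|\nabla H|^2,\qquad \cA H=-\frac1nP^n\operatorname{div}(P^{2-n}\nabla H).
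\]
With $L_v=-\Delta+\Lambda-pv^{p-1}$, equation \eqref{cyl} gives
\begin{equation}\label{gst}
\|vH\|^2=Z\av{H^2+(p-1)\Gamma H},\qquad L_v(vH)=(p-1)v^p(\cA-1)H.
\end{equation}
The operator $\cA$ is self-adjoint in $L^2(\mu)$, with form $\av{\Gamma H}$ on $\{H\mid vH\in H^1(\mathcal C)\}$. Its spectrum is discrete because $v\to0$ at infinity. If $vU$ is another positive solution, then
\begin{equation}\label{ratio}
\cA U=f(U),\qquad f(U):=\frac{U^p-U}{p-1}.
\end{equation}
For a function $g$ of one variable, $g[U_1,U_2]=\int_0^1g'(U_2+r(U_1-U_2))\,dr$ denotes the divided difference.

If $v$ is extremal, then \eqref{ckn} and \eqref{gst} give
\begin{equation}\label{sob}
\|H\|_{p+1}^2\le\|H\|_2^2+\sigma(p-1)\av{\Gamma H}
\end{equation}
with $\sigma=1$. For $v=v_0$ this holds with $\sigma=\Lambda/\Lambda_{FS}$, by (F3). Indeed, in the variable $\alpha t$ the measure does not depend on $\alpha$, and only the angular part of $\Gamma$ does, through the factor $\alpha^{-2}$. When $\sigma\le\frac54$, \eqref{sob} implies
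\begin{equation}\label{poin}
\operatorname{Var}H\le\sigma\av{\Gamma H},\qquad \operatorname{Ent}(H^2)\le3\av{\Gamma H},\qquad \|H-\av H\|_r\le C_r\|\sqrt{\Gamma H}\|_r
\end{equation}
for $r\ge2$, where $\operatorname{Ent}(H^2)=\av{H^2\log(H^2/\av{H^2})}$. The first inequality follows by expanding at $H=1$, and the second by Jensen's inequality. The third follows by applying the first to $|H-\av H|^{r/2}$ and iterating.

\begin{lemma}\label{lemRH}
Assume \eqref{sob} with $\sigma\le\frac54$. Let $\cA\psi=V\psi+F$ weakly, where $V\le C+C\frac{\overline U^{p-1}-1}{p-1}$ for some function $\overline U$ with $1\le\overline U=O(1)$. Then $\|\psi\|_r\lesssim\|\psi\|_1+\|F\|_r$ for each $r\ge2$.
\end{lemma}
\begin{proof}
Fix $q\ge1$. We have $\|\overline U^{q(p-1)}\|_{n/2}=\av{\overline U^{q(p+1)}}^{2/n}\le1+C_q/n$. The inequalities of Bernoulli and H\"older and \eqref{sob} give
\[
q\Big\langle\frac{\overline U^{p-1}-1}{p-1}H^2\Big\rangle\le\frac{\|\overline U^{q(p-1)}\|_{n/2}\|H\|_{p+1}^2-\|H\|_2^2}{p-1}\le C_q\av{H^2}+2\av{\Gamma H}.
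\]
Test the equation with $\psi\min\{|\psi|,R\}^{r-2}$ and put $H=\psi\min\{|\psi|,R\}^{\frac{r-2}2}$. Taking $q$ large, we get
\[
\av{\Gamma H}\lesssim\av{H^2}+\|F\|_r\av{H^2}^{1-\frac1r}.
\]
Hence either $\av{H^2}\le\|F\|_r^r$, or $\operatorname{Ent}(H^2)\lesssim\av{H^2}$. In the second case Jensen's inequality gives $\av{H^2}^{1/r}\lesssim\av{|H|^{2/r}}\le\|\psi\|_1$. Now let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lemU}
Let $v$ and $v'=vU$ be positive solutions, both satisfying \eqref{sob} with $\sigma\le\frac54$. If $Z'/Z\to1$ and $\mu'-\mu\to0$ in total variation, then $U^{\pm1}=1+o(1)$ with respect to both measures.
\end{lemma}
\begin{proof}
Since $U^{p+1}=\frac{Z'}Z\frac{d\mu'}{d\mu}$, we have $U\to1$ in measure. By \eqref{ratio}, $L=-\log U$ satisfies $\cA L+\Gamma L=-\frac{U^{p-1}-1}{p-1}\le L$. Test this with $e^{rL_+}\min\{L_+/\epsilon,1\}$ and let $\epsilon\to0$:
\[
(r+1)\av{e^{rL_+}\Gamma L_+}\le\av{L_+e^{rL_+}},\qquad r\ge0.
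\]
For $r=0$ this gives $\operatorname{Var}L_+\lesssim\av{L_+}$. As $L_+\to0$ in measure, $\av{L_+}$ is bounded by Chebyshev's inequality. So $L_+$ is bounded in $L^2$, and $\av{L_+}\to0$.

Let $g(r)=\log\av{e^{rL_+}}$. The entropy inequality for $e^{rL_+/2}$ gives $rg'-g\le\frac{3r^2}{4(r+1)}g'$, that is, $g'\le(\frac1r+\frac3{r+4})g$. Therefore $g(r)\le r(1+\frac r4)^3\av{L_+}$, and $U^{-1}=O(1)$ with respect to $\mu$. By symmetry $U=O(1)$ with respect to $\mu'$. The formula for $d\mu'/d\mu$ and the convergence in measure finish the proof.
\end{proof}

The last tool is the conformal identity. Put
\[
P_*^2=\frac{(n-2)(n-N)}{4\lambda},\qquad Y=\frac{n-2}2\Big(1-\frac{P^2}{P_*^2}\Big),\qquad h=\sqrt N\cosh t\cos\theta,
\]
\[
X=\sinh t\cos\theta\,\partial_t+\cosh t\sin\theta\,\partial_\theta,\qquad \zeta=\frac kNh-\frac{n-2}{\sqrt N}Xw.
\]

\begin{lemma}\label{lemKW}
Every positive solution $v$ satisfies
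\begin{equation}\label{kw}
(\cA-1)\zeta=\frac{2(b-a)}N\,h(Y+1),\qquad \av{hY}=0.
\end{equation}
If $vU$ is another positive solution, then
\begin{equation}\label{kw2}
\av{hK(U)}=0,\qquad K(U):=YU^2+2Uf(U).
\end{equation}
\end{lemma}
\begin{proof}
Let $h_0=h/\sqrt N$. The field $X$ is conformal Killing with $\operatorname{div}X=Nh_0$. So, for $Jv=Xv+a_ch_0v=\frac{\sqrt N}2v\zeta$, the conformal Laplacian satisfies
\[
(-\Delta+a_c^2)Jv=\Big(X+\frac{N+2}2h_0\Big)(-\Delta+a_c^2)v.
\]
Inserting $(-\Delta+a_c^2)v=v^p-\lambda v$ gives $L_vJv=h_0\big(\frac{2(n-N)}{n-2}v^p-2\lambda v\big)$. By \eqref{gst}, this is the first identity. Integrate it against $\mu$ and use $\av{Jv/v}=(a_c-\frac N{p+1})\av{h_0}=-(b-a)\av{h_0}$ to get the second. Finally, $K(U)=U^{p+1}Y'$, where $Y'$ is the function $Y$ of the solution $vU$.
\end{proof}

\section{The profile of extremal functions in high dimensions}
Let $v$ be a normalized extremal. Define
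\[
\bar P=e^{\av w},\quad \hat P=\frac P{\bar P},\quad \ell=\frac{\bar P}{\sqrt n},\quad \theta_0=\av\theta,\quad s=\frac t\ell,\quad y=\frac{\theta-\theta_0}\ell,
\]
\[
G=n\,\partial_sw,\qquad M=n\,\partial_yw\ge0,\qquad m=\av M>0,\qquad S=M-k\ell\cot\theta.
\]
For a function $H$ of $(s,y)$ we have $\Gamma H=\hat P^2|\nabla_{s,y}H|^2$ and
\begin{equation}\label{ibp}
\av{\partial_sH}=\av{GH},\qquad \av{\partial_yH}=\av{SH}.
\end{equation}
By translation and rotation invariance, $G$ and $M\omega_i/\sin\theta$ ($i<N$) are eigenfunctions of $\cA$ with eigenvalue $1$. In particular,
\begin{equation}\label{eqM}
\cA M=VM,\qquad V:=1-\frac{k\ell^2\hat P^2}{\sin^2\theta}\le1.
\end{equation}
Stationarity under $t\mapsto ct$ gives $\int v_t^2=Z/n$. Together with $\|v\|^2=Z$, this reads
\begin{equation}\label{energy}
\av{\hat P^2G^2}=\frac n{n-2},\qquad \av{\hat P^2M^2}+n\alpha^2\av{P^2}=\frac{n(n-1)}{n-2}.
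\end{equation}

\begin{lemma}\label{lem31}
We have $\ell\lesssim N^{-1/2}$, $m\lesssim\sqrt N$ and $M=O(m)$. The functions $s$, $y$, $G$, $e^{|t|}$, $\hat P^{\pm1}$ and $\sin\theta_0/\sin\theta$ are $O(1)$. Moreover,
\begin{gather}
w-\av w=O\Big(\frac{1+m}n\Big),\qquad \sin^2\theta_0=N\ell^2\big(1+O(N^{-1})\big),\label{a1}\\
m=k\ell\cot\theta_0+O(N^{-1/2}),\qquad S=y+(M-m)+O(N^{-1/2}),\label{a2}\\
\frac{\sin\theta}{\sin\theta_0}=1+\frac mNy+O(N^{-1}).\label{a3}
\end{gather}
\end{lemma}
\begin{proof}
{\it Step 1: moments.} Take $H=P^r$ in the first identity of \eqref{gst} and drop $\Lambda\int v^2H^2$. Then take $H=e^{rt}$ and drop $\int|\nabla(vH)|^2$. We obtain, respectively,
\[
\av{\Gamma H}\le\frac{r^2}{n-2-4r}\av{H^2},\qquad \av{\Gamma H}\le\frac{(n-2)r^2}{4(\Lambda-r^2)}\av{H^2}.
\]
Since $\Lambda\gtrsim nN$, \eqref{poin} gives $\av{e^{2rF}}\le(1+Cr^2/N)\av{e^{rF}}^2$ for $F\in\{w,t\}$ and bounded $r$. Iterating along $r/2,r/4,\dots$ yields $\av{e^{r(F-\av F)}}\le1+C/N$. Thus $\hat P^{\pm1}$ and $e^{|t|}$ are $O(1)$. Since $\Gamma s=\Gamma y=\hat P^2$, \eqref{poin} shows that $s$ and $y$ are $O(1)$.

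By \eqref{energy} and $n\alpha^2>N-1$, we have $\ell^2\lesssim1/N$. Lemma \ref{lemRH} gives $G=O(1)$ and $M=O(m)$, and then \eqref{poin} gives the first part of \eqref{a1}.

\smallskip
{\it Step 2: the latitude.} By \eqref{eqM},
\[
\av{\Gamma(M\sin\theta)}=\av{M^2\sin^2\theta}-\ell^2\av{\hat P^2M^2(k-\cos^2\theta)}.
\]
The Poincar\'e inequality with $\sigma=1$ therefore gives
\begin{equation}\label{cabre}
(k-1)\ell^2\av{\hat P^2M^2}\le\av{M\sin\theta}^2.
\end{equation}
By \eqref{ibp}, $\av{M\sin\theta}=(N-1)\ell\av{\cos\theta}$, so $m\lesssim\sqrt N$. Apply the Cauchy-Schwarz inequality in \eqref{cabre}, and sum the Poincar\'e inequalities for $\omega_1,\dots,\omega_{N-1}$. This gives
\begin{equation}\label{two}
\av{\hat P^{-2}\sin^2\theta}\ge(k-1)\ell^2,\qquad \av{\sin^2\theta}\le(N-1)\ell^2\av{\hat P^2}.
\end{equation}
As $\sin\theta=\sin\theta_0+O(\ell)$, the first bound shows that $\sin\theta_0\gtrsim\sqrt N\ell$. Hence
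\[
\frac{\sin\theta}{\sin\theta_0}=1+(\ell\cot\theta_0)y+O(N^{-1}),\qquad \hat P=1+(w-\av w)+O(N^{-1}).
\]
The linear terms are $O(N^{-1/2})$ and have mean zero. So \eqref{two} gives the second part of \eqref{a1}.

\smallskip
{\it Step 3: expansion of $S$.} Formula \eqref{ibp} with $H=\cos\theta\sin^{1-r}\theta$ reads
\[
(k+1-r)\av{\sin^{-r}\theta}=(k+2-r)\av{\sin^{2-r}\theta}+\ell^{-1}\av{M\cos\theta\sin^{1-r}\theta}.
\]
By H\"older's inequality, $1/\sin\theta=O(1/(\sqrt N\ell))=O(1/\sin\theta_0)$. The sine of any angle between $\theta$ and $\theta_0$ is at least $\min\{\sin\theta,\sin\theta_0\}$. So Taylor's formula and \eqref{a1} give
\[
k\ell\cot\theta=k\ell\cot\theta_0-y+O(N^{-1/2}).
\]
Since $\av S=\av y=0$, we obtain \eqref{a2}, and \eqref{a3} follows.
\end{proof}

Put $\delta=(1+m)/N$, so that $\delta\lesssim N^{-1/2}$. The next lemma shows that $\bar P$ and $m$ are essentially determined by the parameters.

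\begin{lemma}\label{lem32}
We have $V=O(\delta)$, $M=m(1+O(\delta))$, and
\begin{equation}\label{det}
P_*^2=\frac{n-2}n\bar P^2\Big(1+O\Big(\frac{(1+m)^2}{nN}\Big)\Big),\qquad m^2=N\Xi+O\Big(\frac{(1+m)^2}N\Big).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lem31},
\begin{equation}\label{V}
V=\frac{2m}Ny-2(w-\av w)+O(N^{-1})=O(\delta).
\end{equation}
Thus $\cA(M-m)=O(\delta m)$. The Poincar\'e inequality and Lemma \ref{lemRH} give $M-m=O(\delta m)$.

Let $\varpi=M\cosh t\sin\theta$. By \eqref{ibp} with $H=P^j\cosh t\sin\theta$,
\[
(N-1)\ell\av{P^j\cosh t\cos\theta}=\Big(1-\frac jn\Big)\av{\varpi P^j}.
\]
Therefore $\av{hY}=0$ is equivalent to $P_*^2=\frac{n-2}n\av{\varpi P^2}/\av\varpi$. Now $\varpi/\av\varpi=1+O(\delta)$, $\hat P^2=1+O((1+m)/n)$ and $\av{\hat P^2}=1+O((1+m)^2/n^2)$. This proves the first formula in \eqref{det}.

Likewise $\av{\hat P^2M^2}=m^2(1+O(\delta^2))$. Hence \eqref{energy} gives $m^2=D+O((1+m)^2/N)$, where
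\[
D=\frac n{n-2}\big(n-1-n\alpha^2P_*^2\big),\qquad \alpha^2P_*^2=\frac{(n-N)\Lambda}{(n-2)\lambda}.
\]
For fixed $n$ and $N$, $D$ is an affine function of $\Xi$. At $\Xi=1$ it equals $\frac{n(nN-3n+2)}{(n-2)^2}=N+O(1)$. At $\Xi=0$, by \eqref{lfs}, it equals $\frac n{n-2}\cdot\frac{N-n}{(n-1)(N-1)-1}=O(N^{-1})$. So $D=N\Xi+O(\Xi+N^{-1})$, which implies the second formula.
\end{proof}

We may assume that $\beta\to\beta_\infty\in[0,1]$. Define $I\in[1,2]$ by
\[
I(I-1)=2\beta_\infty,\qquad\text{that is,}\qquad I=\tfrac12\big(1+\sqrt{1+8\beta_\infty}\big).
\]
Let $\rho$ be the density of $(s,y)$ under $\mu$, and let $\rho_I$ be the probability density proportional to $e^{-(s^2+Iy^2)/2}$.

\begin{lemma}\label{lem33}
We have $G=s+o(1)$, $S=Iy+o(1)$, $\zeta=-Iy+o(1)$, and $\rho\to\rho_I$ in $L^1(\bbr^2)$. Moreover,
\begin{equation}\label{wexp}
n(w-\av w)=my+\frac{s^2-1}2+\frac{I-1}2\Big(y^2-\frac1I\Big)+o(1).
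\end{equation}
\end{lemma}
\begin{proof}
By \eqref{energy}, \eqref{ibp} and \eqref{poin}, we have $\av{G^2}\to1$, $\av{sG}=1$ and $\av{s^2}\le1+o(1)$. Thus $G=s+o(1)$.

Let $B=M-m$, which is $O(1)$ by Lemma \ref{lem32}. The gradient of $nw-my$ is $(G,B)$, so $n(w-\av w)=my+O(1)$. By \eqref{V} and \eqref{det},
\[
\cA B=VM=2m^2\Big(\frac1N-\frac1n\Big)y+o(1)=2\beta_\infty y+o(1).
\]
We may assume that $\av{y^2}\to\varsigma$. Since $\av{yS}=1$, \eqref{a2} gives $\av{yB}\to1-\varsigma$. Testing the equation for $B$ with $y$ and with $B$, we find
\[
\av{\hat P^2\partial_yB}\to2\beta_\infty\varsigma,\qquad \av{\Gamma B}\to2\beta_\infty(1-\varsigma).
\]
If $\beta_\infty=0$, then $B=o(1)$ and $S=y+o(1)$, as claimed. Otherwise put $I'=1+2\beta_\infty\varsigma$. Then
\[
\av{S^2}=\av{Sy}+\av{\partial_yB}+o(1)\to I'.
\]
The Cauchy-Schwarz inequality gives $(2\beta_\infty\varsigma)^2\le2\beta_\infty(1-\varsigma)$, that is, $I'\varsigma\le1$. Hence $\av{(S-I'y)^2}\to I'(I'\varsigma-1)\le0$. It follows that $S=I'y+o(1)$ and $\varsigma=1/I'$, so that $I'=I$.

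Now $B=(I-1)y+o(1)$, and \eqref{poin} gives \eqref{wexp}. The claim on $\zeta$ follows from
\[
\zeta=-\frac{\cosh t\sin\theta}{\sqrt N\ell}\Big(S-\frac2nM\Big)-\frac{n-2}n\cdot\frac{\sinh t\cos\theta}{\sqrt N\ell}\,G.
\]
Finally, the range of $(s,y)$ exhausts $\bbr^2$, and $\nabla\rho=-\rho\,(G,S)$. Thus $\nabla(\rho/\rho_I)\to0$ in $L^1_{loc}$. The densities $\rho$ are tight, so $\rho\to\rho_I$ in $L^1$.
\end{proof}

The operator $\cA_\infty=-\partial_s^2-\partial_y^2+s\partial_s+Iy\partial_y$ has the Hermite polynomials as an orthogonal eigenbasis of $L^2(\rho_I)$. The one of degree $i$ in $s$ and $j$ in $y$ has eigenvalue $i+Ij$.

\begin{lemma}\label{lem34}
Let $\psi=\psi(s,y)$ satisfy $\|\psi\|_2=1$ and $\|(\cA-E)\psi\|_2\to0$ for a fixed $E\in\bbr$. Then, along a subsequence, $\|\psi-\psi_\infty\|_2\to0$ for a nonzero polynomial $\psi_\infty$ with $\cA_\infty\psi_\infty=E\psi_\infty$.
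\end{lemma}
\begin{proof}
Since $\av{\Gamma\psi}\lesssim1$, the functions $\psi\rho$ are bounded in $W^{1,1}_{loc}$. Along a subsequence, $\psi$ therefore converges a.e. to some $\psi_\infty$. By the entropy inequality, $\av{\psi^2 1_{\{|\psi|>R\}}}\lesssim1/\log R$. Hence $\psi\sqrt\rho\to\psi_\infty\sqrt{\rho_I}$ in $L^2(\bbr^2)$. For a fixed polynomial $\varphi$,
\[
\cA\varphi=\hat P^2\Big(-\Delta_{s,y}\varphi+\big(1-\tfrac2n\big)G\partial_s\varphi+\big(S-\tfrac2nM\big)\partial_y\varphi\Big)=\cA_\infty\varphi+o(1).
\]
So $\psi_\infty$ is orthogonal to every Hermite polynomial whose eigenvalue is not $E$. Thus it is a polynomial eigenfunction, and the moment bounds give $\|\psi-\psi_\infty\|_2\to0$.
\end{proof}

Let $1+\ve$ be the lowest eigenvalue of $\cA$ on the orthogonal complement of $1$, $G$ and $M\omega_i/\sin\theta$ ($i<N$). Let $1+\ve_s$ be its lowest eigenvalue on symmetric functions of mean zero. Then $0\le\ve\le\ve_s$.

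\begin{lemma}\label{lem35}
We have $\ve_s\to I-1$ and $\ve\ge\min\{\ve_s,1-o(1)\}$.
\end{lemma}
\begin{proof}
The test function $y$ gives $\limsup(1+\ve_s)\le I$. Lemma \ref{lem34} gives $\liminf(1+\ve_s)\ge\min\{I,2\}=I$. By the same lemma, an eigenfunction $\psi(s,y)$ which is odd in $s$ and orthogonal to $G$ has eigenvalue at least $2-o(1)$.

The remaining sectors consist of products of a function $F(s,y)$ with a spherical harmonic of degree $j\ge1$ on $\mathbb S^{N-2}$. For $\|F\|_2=1$ the Rayleigh quotient is
\[
\av{\Gamma F}+\frac{j(j+k-1)}k\av{(1-V)F^2}.
\]
If it stays bounded, then $F^2$ is uniformly integrable. As $1-V\ge0$ and $V=o(1)$, we get $\av{(1-V)F^2}\ge1-o(1)$. For $j\ge2$ the quotient is thus at least $2-o(1)$. For $j=1$ we have $F\perp M$, so $\av F\to0$ by Lemma \ref{lem32}. Then $\av{\Gamma F}\ge1-o(1)$, and the same bound holds.
\end{proof}

\section{Uniqueness and the spectral gap}
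The aim of this section is the following result.

\begin{proposition}\label{prop}
Let $v$ and $v'$ be normalized extremals for the same parameters. Then $v=v'$ for large index, and
\[
\ve=(1+o(1))\,\tfrac12\big(\sqrt{1+8\beta}-1\big).
\]
\end{proposition}

It suffices to find, in any sequence, a subsequence along which this holds. By Lemma \ref{lem35}, the formula for $\ve$ is already known if $\beta_\infty>0$. If $\beta_\infty=0$, then $\ve=\ve_s$, and we must show that $\ve_s=(2+o(1))\beta$. Quantities attached to $v'$ carry a prime.

\begin{lemma}\label{lem41}
We have $m'-m\to0$ and $(v'/v)^{\pm1}=1+o(1)$.
\end{lemma}
\begin{proof}
By \eqref{det}, $\ell'/\ell=1+O(1/n)$ and $|m^2-m'^2|\lesssim(1+m+m')^2/N$. The latter gives $|m-m'|\lesssim N^{-1/2}$. By \eqref{a2}, $k\ell|\cot\theta_0-\cot\theta_0'|\lesssim N^{-1/2}$, and both angles are at most $\frac\pi2+o(1)$. By \eqref{a1}, $\theta_0-\theta_0'=o(\ell)$. So Lemma \ref{lem33} shows that $\mu'-\mu\to0$ in total variation. Both functions are extremal, so $Z'=Z$, and Lemma \ref{lemU} applies.
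\end{proof}

\subsection{The case where $m$ stays away from zero}
We may assume that $m\to m_\infty\in(0,\infty]$. By Lemma \ref{lem31} and \eqref{det},
\[
h=m-y\sin^2\theta_0+o(1),\qquad Y+1=-n(w-\av w)+O\big((1+m)^2/N\big).
\]
If $m_\infty=\infty$, then $h/m=1+o(1)$ and $(Y+1)/m=-y+o(1)$ by \eqref{wexp}. If $m_\infty<\infty$, then $I=1$, $\sin\theta_0\to1$, and
\[
h(Y+1)=-(m-y)\Big(my+\frac{s^2-1}2\Big)+o(1).
\]
In both cases, provided that $I=1$,
\begin{equation}\label{key}
\av{h(Y+1)\psi}=-m^2(1+o(1))\qquad\text{whenever }\|\psi-y\|_2\to0.
\end{equation}

Suppose that $U=v'/v\not\equiv1$ along a subsequence, and let $\psi=(U-1)/\|U-1\|_2$. Then $\cA\psi=f[U,1]\psi$, and $f[U,1]=1+o(1)$ by Lemma \ref{lem41}. Lemma \ref{lemRH} with $\overline U=\max\{1,U\}$ gives $\psi=O(1)$, so $(\cA-1)\psi=o(1)$. As $\psi$ is even in $s$, Lemma \ref{lem34} forces $I=1$ and $\psi=\pm y+o(1)$. On the other hand, Lemma \ref{lemKW} gives
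\[
\av{hK[U,1]\psi}=0,\qquad\text{while}\qquad K[U,1]=2(Y+1)+o(m).
\]
This contradicts \eqref{key}. Hence $v'=v$.

Next let $\beta_\infty=0$, and let $\psi$ be a symmetric eigenfunction with eigenvalue $1+\ve_s$ and $\|\psi\|_2=1$. By Lemma \ref{lem34} we may assume that $\|\psi-y\|_2\to0$. By \eqref{kw},
\begin{equation}\label{pair}
\ve_s\av{\zeta\psi}=\frac{2(b-a)}N\av{h(Y+1)\psi}.
\end{equation}
Since $\av{\zeta\psi}\to-1$, \eqref{key} and \eqref{det} give $\ve_s=(2+o(1))(b-a)m^2/N=(2+o(1))\beta$.

\subsection{The case $m\to0$}
Now $\beta\to0$ and $I=1$. By \eqref{a1}, \eqref{a2} and \eqref{energy},
\begin{equation}\label{near}
N\ell^2\to1,\qquad \theta_0=\frac\pi2+o(\ell),\qquad \alpha^2\bar P^2=1+\frac{1+o(1)}n.
\end{equation}
In particular $n\alpha^2/N\to1$ and $\Lambda/\Lambda_{FS}\to1$, so $v_0$ satisfies \eqref{sob} with $\sigma\to1$.

We expand around $v_0$, whose quantities carry the index $0$, and keep the coordinates $(s,y)$ of $v$. In this subsection $O(\cdot)$ and $o(\cdot)$ refer to $\mu_0$, which is proportional to $\cosh^{-n}(\alpha t)\,dt\,d\omega$. Since $P_0=\cosh(\alpha t)/\alpha$, direct computation with \eqref{near} and \eqref{det} gives $\rho_0\to\rho_1$ in $L^1$, $s,y=O(1)$, $G_0=s+o(1)$, $S_0=y+o(1)$, and
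\begin{equation}\label{rad}
\begin{gathered}
n(w_0-\log\bar P)=\frac{s^2-1}2+o(1),\qquad Y_0+1=\frac{1-s^2}2+o(1),\\
h=-y+o(1),\qquad \zeta_0=-y+o(1).
\end{gathered}
\end{equation}
Thus Lemma \ref{lem34} also holds for $\cA_0$.

Put $U_0=1$, $U_1=v/v_0$ and $U_2=v'/v_0$. By \eqref{wexp} and \eqref{rad}, $U_1\to1$ in measure. Also $\mu-\mu_0\to0$ in total variation. Since $U_1^{p+1}=\frac Z{Z_0}\frac{d\mu}{d\mu_0}$, it follows that $Z/Z_0\to1$. The same applies to $v'$, and Lemma \ref{lemU} gives $U_i^{\pm1}=1+o(1)$.

Let $\gamma\in(0,1)$ solve $\gamma(\gamma+n-2)=(n-1)\Lambda_{FS}/\Lambda$. Let $\phi=c\cos\theta\cosh^{-\gamma}(\alpha t)$, with $c>0$ chosen so that $\av{\phi^2}_0=1$. A direct calculation shows that $\cA_0\phi=\nu\phi$, where $\nu=\gamma(\gamma+n-1)/n$, and that
\[
\phi=-y+o(1),\qquad \Gamma_0\phi=1+o(1).
\]
We have $n(1-\nu)=(1-\gamma)(n+\gamma)$ and $(n-1)(1-\Lambda_{FS}/\Lambda)=(1-\gamma)(n-1+\gamma)$. Also $(b-a)\Lambda/\lambda=\frac{n-2}n\alpha^2P_*^2\to1$. Hence
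\begin{equation}\label{nu}
1-\nu=(1+o(1))(1-\Lambda_{FS}/\Lambda)=(1+o(1))\beta.
\end{equation}

By Lemma \ref{lem34}, $\|\psi\|_2\lesssim\|(\cA_0-1)\psi\|_2$ for symmetric $\psi\perp\phi$. For symmetric $F$, let $TF$ be the symmetric solution orthogonal to $\phi$ of
\[
(\cA_0-1)TF=F-\av{F\phi}_0\,\phi.
\]
Lemma \ref{lemRH} gives $\|TF\|_r\lesssim\|F\|_r$ for each $r\ge2$.

Let $K$ be the function in \eqref{kw2} attached to $v_0$. We expand
\[
f(1+z)=z+c_2z^2+c_3z^3+\cdots,\qquad K(1+z)=Y_0+k_1z+k_2z^2+k_3z^3+\cdots,
\]
where
\[
c_2=\frac p2,\quad c_3=\frac{p(p-2)}6,\quad k_1=2(Y_0+1),\quad k_2=Y_0+2+p,\quad k_3=\frac{p(p+1)}3.
\]
The derivatives of $f$ of order at most four are bounded by $C(U^4+U^{-4})$, uniformly in $p\in(1,2]$. So the Taylor remainders below have the expected size in every $L^r$. Define
\begin{gather*}
\phi_2=c_2T\phi^2,\qquad \phi_3=T(2c_2\phi\phi_2+c_3\phi^3),\\
A_1=\av{hk_1\phi}_0,\qquad A_3=\av{h(k_1\phi_3+2k_2\phi\phi_2+k_3\phi^3)}_0.
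\end{gather*}
From $\cA_0\phi^j=j\nu\phi^j-j(j-1)\phi^{j-2}\Gamma_0\phi$ we get
\[
\phi_2=\tfrac12\phi^2-1+o(1),\qquad \phi_3=\tfrac16(\phi^3-3\phi)+o(1).
\]
By \eqref{rad}, the term $Y_0+1$ averages out in $s$. With a standard normal variable $\xi$, we conclude that
\begin{equation}\label{A3}
A_3\to\mathbb E\Big[4\xi^2\Big(\frac{\xi^2}2-1\Big)+\frac23\xi^4\Big]=4.
\end{equation}

Put $\kappa_i=\av{U_i\phi}_0$. Then $\kappa_0=0$ and $\kappa_1,\kappa_2\to0$. Moreover $\kappa_1,\kappa_2>0$, by the monotonicity in (F2).

\begin{lemma}\label{lem42}
Let $i,j\in\{0,1,2\}$, $\kappa=\max\{\kappa_i,\kappa_j\}$ and $0\le\eta\to0$. Let $\Psi\not\equiv0$ be a symmetric solution of
\[
\cA_0\Psi=\big(f[U_i,U_j]+\eta U_i^{p-1}\big)\Psi.
\]
Then $\av{\Psi\phi}_0\ne0$. If $\av{\Psi\phi}_0=1$, then $\Psi=\phi+o(1)$ and
\[
\av{hK[U_i,U_j]\Psi}_0=A_1+A_3(\kappa_i^2+\kappa_i\kappa_j+\kappa_j^2)+O(\kappa^3+\eta).
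\]
\end{lemma}
\begin{proof}
Let $E=f[U_i,U_j]-1+\eta U_i^{p-1}$, which is $o(1)$. Then
\begin{equation}\label{fix}
\Psi=\av{\Psi\phi}_0\,\phi+T(E\Psi).
\end{equation}
Lemma \ref{lemRH} with $\overline U=\max\{1,U_1,U_2\}$ gives $\Psi=O(\|\Psi\|_2)$. Hence $\Psi=O(|\av{\Psi\phi}_0|)$, which proves the first two claims.

Apply this to $z_i=U_i-1$, with the pair $(i,0)$ and $\eta=0$. It gives $z_i=O(\kappa_i)$. Two iterations of \eqref{fix} then give $z_i=\kappa_i\phi+\kappa_i^2\phi_2+O(\kappa_i^3)$. In the general case,
\[
E=c_2(z_i+z_j)+c_3(z_i^2+z_iz_j+z_j^2)+O(\kappa^3+\eta).
\]
Put $q=\kappa_i^2+\kappa_i\kappa_j+\kappa_j^2$, so that $(\kappa_i+\kappa_j)^2+\kappa_i^2+\kappa_j^2=2q$. Three iterations of \eqref{fix} give
\[
\Psi=\phi+(\kappa_i+\kappa_j)\phi_2+q\phi_3+O(\kappa^3+\eta).
\]
Consequently, up to $O(\kappa^3+\eta)$,
\[
K[U_i,U_j]\Psi=k_1\phi+(\kappa_i+\kappa_j)(k_1\phi_2+k_2\phi^2)+q(k_1\phi_3+2k_2\phi\phi_2+k_3\phi^3).
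\]
The middle term is even under $\theta\mapsto\pi-\theta$, while $h$ is odd. The lemma follows.
\end{proof}

By \eqref{kw2}, $\av{hK(U_i)}_0=0$ for $i=0,1,2$. Lemma \ref{lem42} with $\Psi=(U_i-1)/\kappa_i$ therefore gives
\begin{equation}\label{bif}
A_1+A_3\kappa_i^2=O(\kappa_i^3),\qquad i=1,2.
\end{equation}
Suppose that $v\ne v'$ and, say, $\kappa_1\le\kappa_2$. Lemma \ref{lem42}, with $\Psi$ a multiple of $U_1-U_2$, gives
\[
A_1+A_3(\kappa_1^2+\kappa_1\kappa_2+\kappa_2^2)=O(\kappa_2^3).
\]
Subtracting \eqref{bif} for $i=1$, we get $A_3\kappa_2(\kappa_1+\kappa_2)=O(\kappa_2^3)$. This contradicts \eqref{A3}, so $v=v'$.

It remains to compute $\ve_s$, which tends to $0$. Let $\psi$ be a symmetric eigenfunction of $\cA$ with eigenvalue $1+\ve_s$. By \eqref{gst}, $\Psi=U_1\psi$ satisfies the equation of Lemma \ref{lem42} with $i=j=1$ and $\eta=\ve_s$. Normalize it by $\av{\Psi\phi}_0=1$, so that $\av{\zeta\psi}\to1$. Since $K'(U_1)=2U_1^p(Y+1)$, the identity \eqref{pair} becomes
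\[
(1+o(1))\ve_s=\frac{b-a}N\av{hK'(U_1)\Psi}_0=\frac{b-a}N\big(A_1+3A_3\kappa_1^2+O(\kappa_1^3+\ve_s)\big).
\]
By \eqref{bif} and \eqref{A3}, $\ve_s=-(2+o(1))\frac{b-a}NA_1$. On the other hand, pairing \eqref{kw} for $v_0$ with $\phi$ gives
\[
\frac{b-a}NA_1=(\nu-1)\av{\zeta_0\phi}_0=(1+o(1))(\nu-1).
\]
By \eqref{nu}, $\ve_s=(2+o(1))\beta$. This completes the proof of Proposition \ref{prop}.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}:} Proposition \ref{prop} holds along every sequence of parameters with $N\to\infty$. Hence there is $N_0$ such that, for all $N\ge N_0$ and all $(a,b)$ in \eqref{region}, the normalized extremal is unique and $\ve>0$. By (F2), uniqueness gives $(1)$. By \eqref{gst}, $\ve>0$ gives $(2)$.\hfill$\Box$

\section{Stability of the CKN inequality}
We now fix $N\ge N_0$ and $(a,b)$ in \eqref{region}, and follow the scheme of Bianchi and Egnell \cite{BE} on the cylinder.

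\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}:} By Theorem \ref{thm1}, $\cZ\setminus\{0\}$ is a smooth manifold. Its tangent space at the normalized extremal $v$ is spanned by $v$, $vG$ and $vM\omega_i/\sin\theta$ ($i<N$). If $\dist(u,\cZ)<\|u\|$, the distance is attained, because translates of $v$ tend weakly to $0$. By homogeneity and invariance we may assume that it is attained at $v$.

Then $u=v(1+\psi)$, with $v\psi$ orthogonal in $H^1(\mathcal C)$ to the tangent space. As $1$, $G$ and $M\omega_i/\sin\theta$ are eigenfunctions of $\cA$, the function $\psi$ is orthogonal to them in $L^2(\mu)$. The functional $e$ is $C^2$ away from $0$, so \eqref{gst} gives
\[
e(u)=Z(p-1)\av{\Gamma\psi-\psi^2}+o(\|v\psi\|^2),\qquad \|v\psi\|^2=Z\av{\psi^2+(p-1)\Gamma\psi},
\]
where $o(\cdot)$ now refers to $\|v\psi\|\to0$. Since $\av{\Gamma\psi}\ge(1+\ve)\av{\psi^2}$, with equality for an eigenfunction,
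\begin{equation}\label{cloc}
c_{loc}=\frac{(p-1)\ve}{p+(p-1)\ve}=\frac{4\ve}{n+2+4\ve}>0.
\end{equation}
Proposition \ref{prop} and $n=N/(1+a-b)$ turn this into \eqref{const}. The error is uniform in $(a,b)$, because the sequence of parameters in that proposition was arbitrary.

If \eqref{stab} failed, there would be $u_j$ with $\|u_j\|=1$ and $e(u_j)/\dist^2(u_j,\cZ)\to0$. Then $e(u_j)\to0$, so $\dist(u_j,\cZ)\to0$ by (F1). This contradicts \eqref{cloc}.

Finally, let $u=v(1+\psi)$, where $v$ is a nearest point of $\cZ_0$. Then $\psi$ is orthogonal to the eigenspace of $\cA$ with eigenvalue $1$, and
\[
\mathcal R(u)=\|L_v(v\psi)\|_{H^{-1}}+o(\|v\psi\|).
\]
Identify $H^{-1}$ with $H^1$ through the inner product. By \eqref{gst}, $L_v$ then acts on the eigenspace of $\cA$ with eigenvalue $E$ as multiplication by $\frac{(p-1)(E-1)}{1+(p-1)E}$. The relevant eigenvalues are $E=0$ and $E\ge1+\ve$. Hence $c_{crit}=\min\{p-1,c_{loc}\}$. By Proposition \ref{prop}, $\ve\le1+o(1)$ as $N\to\infty$, so $c_{crit}$ also has the form \eqref{const}.\hfill$\Box$

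\end{document}
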